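# Pontryagin numbers and conformal fields of indefinite metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Bott, a closed oriented Riemannian manifold with a nowhere-zero Killing field has zero Pontryagin numbers. We determine the indices of pseudo-Riemannian metrics for which this remains true. It holds for Lorentzian metrics, even with conformal fields in place of Killing fields: if a closed Lorentzian manifold has a nonzero Pontryagin number, then the identity component of its conformal group is compact. The Lorentzian Lichnerowicz conjecture for vector fields follows for all smooth metrics on such manifolds. For every index greater than one, Bott's theorem fails. In fact, in dimensions at least 8, each rational cobordism class with zero signature has a multiple represented by a manifold carrying a metric of index two and a Killing field without zeros.

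## 1. Introduction

A vector field $v$ on a pseudo-Riemannian manifold $(M,g)$ is *conformal* when its flow $\varphi_t$ satisfies

$$\varphi_t^*g=e^{2\sigma_t}g \tag{1}$$

with some functions $\sigma_t$. Killing fields correspond to $\sigma_t=0$. The *index* of a metric of type $(p,q)$ is $\min(p,q)$. We reserve the word *signature* for the topological invariant.

Let $M$ be closed and oriented. Bott [7] showed that a Riemannian Killing field without zeros forces all Pontryagin numbers of $M$ to vanish. This was extended to arbitrary zero sets, as a residue formula, by Baum and Cheeger [6], and to Riemannian flows by Carrière [9] and Prokhorenkov and Richardson [22]. Bott's proof divides by $g(v,v)$, and so it applies to an indefinite metric only if $v$ is nowhere null. Averaging is not available either, since the flow may have noncompact closure. Whether the theorem itself survives does not seem to have been decided, even for Lorentzian Killing fields. The question belongs to the program of D'Ambra and Gromov [12, 17] concerning closed manifolds on which a noncompact group preserves a rigid geometric structure.

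Theorem 6.1 settles the Lorentzian case: a nonzero Pontryagin number makes the identity component of the conformal group compact. The vanishing theorems of Bott and of Atiyah and Hirzebruch therefore hold for Lorentzian conformal fields (Corollary 6.2).

The same result bears on the Lorentzian Lichnerowicz conjecture for vector fields [15, Conjecture 2]. It asserts that, on a closed Lorentzian manifold of dimension at least 3 which is not conformally flat, every conformal field is Killing for some metric in the conformal class. Earlier results assume real-analyticity [15, 16, 19], local homogeneity, or a large group of transformations [21]; see the survey in [15, Section 1]. Corollary 6.2 proves the conjecture for all smooth metrics on manifolds with a nonzero Pontryagin number.

The second main result, Theorem 9.1, gives counterexamples to Bott's theorem of type $(2,6)$, and of every type $(p,q)$ with $p,q\ge2$ and $p+q=4k\ge12$. It also shows that no linear combination of Pontryagin numbers, except possibly a multiple of the signature, obstructs the existence of a nowhere-zero Killing field.

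Thus, Bott's theorem holds for all metrics of a given index if and only if the index is $0$ or $1$. We do not decide the three individual types $(2,2)$, $(3,5)$, $(4,4)$, or whether the signature must always vanish.

## 2. Preliminaries

Manifolds, metrics and vector fields are of class $C^\infty$. In Sections 2–6, $M$ is closed, connected and oriented, of dimension $n=4k\ge4$. The symbols $|\cdot|$ and $\|\cdot\|$ refer to auxiliary positive definite fibre metrics. *Invariant* means invariant under the flow $\varphi_t$ of $v$. When no measure is named, *almost every* refers to the Lebesgue measure class.

Let $P$ be a linear combination of products of the functions $A\mapsto\operatorname{tr}A^{2j}$, homogeneous of degree $n/2$. Evaluating it on the curvature $R$ of $g$ gives an $n$-form $\mathcal P=P(R)$, called a *Pontryagin form*. Every Pontryagin number is the integral of such a form. One may replace $R$ in $P(R)$ by the Weyl tensor [4, 11]. This identity is algebraic, and so it holds for metrics of all types. Hence $\mathcal P$ depends only on the conformal class of $g$.

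**Theorem 2.1** (Bott [7], Atiyah and Hirzebruch [2]). *Let $v$ be a Killing field of a Riemannian metric on $M$. If $v$ has no zeros, all Pontryagin numbers of $M$ vanish. If $M$ is spin and $v$ is not identically zero, then $\hat A(M)=0$.*

**Theorem 2.2** (Campanino [8]). *If an ergodic invariant probability measure of a smooth flow on $M$ has $n-1$ negative Lyapunov exponents, then it is carried by a fixed point or by an attracting periodic orbit.*

**Remark 2.3.** Consider a flow on a compact metric space and a continuous function $(t,x)\mapsto f_t(x)$, $t\ge0$, with $f_{t+t'}\le f_t+f_{t'}\circ\varphi_t$. For any finite invariant measure $\mu$, Kingman's theorem states that $\bar f=\lim_{t\to\infty}f_t/t$ exists $\mu$-almost everywhere and

$$\int\bar f\,d\mu=\inf_{t>0}\frac1t\int f_t\,d\mu .$$

Thus $\int\bar f\,d\mu$ is upper semicontinuous under weak convergence of invariant measures. This applies in particular to the invariant Borel function

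$$\lambda(x)=\limsup_{t\to\infty}\frac1t\log\|d\varphi_t(x)\|. \tag{2}$$

By Poincaré recurrence, such limits may be evaluated almost everywhere along times $t_j\to\infty$ with $\varphi_{t_j}x\to x$. We also use the standard fact that the Lyapunov exponents of a linear cocycle preserving a flag of subbundles are those of the successive quotients.

For a conformal field $v$, we call the flow *relatively compact* if it is so in the Lie group $\operatorname{Conf}(M,g)$.

**Lemma 2.4.** *Suppose that the flow of a conformal field $v$ is not relatively compact, and preserves a metric conformal to $g$ on an invariant open set $U$. Given a compact set $K\subset U$ and $C>0$, there is $T>0$ such that $\|d\varphi_t(x)\|>C$ whenever $t\ge T$ and $x,\varphi_tx\in K$.*

*Proof.* Otherwise there are $t_j\to\infty$ and $x_j\in K$ such that $d\varphi_{t_j}(x_j)$ converges to a linear isometry between tangent spaces at two points of $K$. Isometries commute with exponential mappings, and so the 2-jets converge as well.

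The group $\operatorname{Conf}(M,g)$ acts properly on the bundle of second-order conformal frames, as a closed group of automorphisms of the Cartan parallelism [18, Theorems I.3.2 and IV.6.1]. Hence a subsequence of $\varphi_{t_j}$ converges. This is a contradiction, since a one-parameter subgroup of a Lie group is either relatively compact or a proper embedding of $\mathbb R$. ∎

For a conformal field $v$, we set

$$\Omega=\{x\in M:g(v_x,v_x)>0\},\qquad \hat g=g/g(v,v)\quad\text{on }\Omega. \tag{3}$$

The open set $\Omega$ is invariant, and $v$ is a unit Killing field of $\hat g$. The next lemma is Bott's transgression argument [7], in the notation of equivariant forms [1].

**Lemma 2.5.** *On $\Omega$ one has $\mathcal P=d\beta$ for some invariant $(n-1)$-form $\beta$.*

*Proof.* Let $\hat\nabla$ and $\hat R$ correspond to $\hat g$. Put $\theta=\hat g(v,\cdot)$ and $\alpha=P(\hat R-\hat\nabla v)$, so that $\alpha$ is an invariant inhomogeneous form with top component $\mathcal P$. The Bianchi identity and the Killing identity $\hat\nabla_u\hat\nabla v=\hat R(u,v)$ give $(d-\iota_v)\alpha=0$. As $(d-\iota_v)\theta=d\theta-1$ and $\iota_vd\theta=0$, we get

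$$\alpha=-(d-\iota_v)\Big[\theta\wedge\sum_{j\ge0}(d\theta)^j\wedge\alpha\Big].$$

It remains to take the components of degree $n$. ∎

The form $\beta$ may be unbounded near $\partial\Omega$. Sections 3–5 prepare a substitute for Stokes's formula.

## 3. Points at which a Pontryagin form is nonzero

Let $V$ be a Lorentzian vector space of dimension $n$. A *boost* is a nonzero element of $\mathfrak{so}(V)$ which is diagonalizable over $\mathbb R$. Its image is a timelike plane.

**Lemma 3.1.** *Let $R$ be an algebraic curvature tensor on $V$ with $P(R)\ne0$. Denote by $H\subset O(V)$ its stabilizer and by $\mathfrak h$ the Lie algebra of $H$. Either $H$ is compact, or the elements of $\mathfrak h$ with real spectrum form a line spanned by a boost.*

*Proof.* We first show that $\mathfrak h$ contains no nilpotent $N\ne0$. Such an $N$ lies in $\mathfrak{so}(V_3)\cong\mathfrak{sl}(2,\mathbb R)$ for some three-dimensional Lorentzian subspace $V_3$. Choose $L\in\mathfrak{so}(V_3)$ with $[L,N]=N$. Since $N\cdot R=0$, the tensor $R$ is a sum of highest-weight vectors. As $t\to\infty$, the tensors $e^{-tL}\cdot R$ therefore converge to an $\mathfrak{so}(V_3)$-invariant curvature tensor $R_0$, and $P(R_0)=P(R)$.

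Split the arguments of $R_0$ according to $V=V_3\oplus V_3^\perp$. The components with exactly one argument in $V_3$ vanish by invariance. For $u\in V_3^\perp$, the invariant trilinear form $R_0(\cdot,\cdot,\cdot,u)$ on $V_3$ is a multiple of the volume form, and so it is zero by the Bianchi identity. Thus $R_0$ is fixed by the isometry equal to $-1$ on $V_3$ and to $1$ on $V_3^\perp$. This isometry reverses orientation, which gives $P(R_0)=0$, a contradiction. (For this effect of orientation-reversing symmetries, compare [13].)

The real algebraic group $H$ is consequently reductive, with a compact derived Lie algebra. Hence $\mathfrak h=\mathfrak k\oplus\mathfrak a$, where $\mathfrak k$ is the Lie algebra of a compact subgroup, while $\mathfrak a$ is central and diagonalizable over $\mathbb R$. The elements with real spectrum are those of $\mathfrak a$, and $\dim\mathfrak a\le1$ since $O(V)$ has real rank one. If $\mathfrak a=0$, then $H$, having finitely many components, is compact. ∎

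The passage from recurrence to isotropy in the next proof is a standard device from [17]. The counting argument in it is a version of Atkinson's theorem [3].

**Proposition 3.2.** *Let $g$ be Lorentzian, and let the flow of a conformal field $v$ fail to be relatively compact. Then almost every point at which $\mathcal P\ne0$ lies in $\Omega$ and has $\lambda>0$.*

*Proof.* On $U=\{\mathcal P\ne0\}$ we use the metric conformal to $g$ with volume density $|\mathcal P|$. It is invariant and has finite volume, so that recurrent points are dense in $U$. Let $R$ be its curvature tensor and $H_x$ the stabilizer of $R_x$.

Suppose that $\varphi_{t_j}x\to x\in U$ and $t_j\to\infty$. In a local orthonormal frame, the differentials $d\varphi_{t_j}(x)$ become elements $L_j\in O(1,n-1)$ with $L_j\cdot R_x\to R_x$. They are unbounded by Lemma 2.4. Orbits of real algebraic actions are locally closed, and so the cosets $L_jH_x$ converge to $H_x$. Hence $H_x$ is noncompact.

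Consider the pairs formed by a point $x\in U$ and a line in $\mathfrak{so}(T_xM)$ whose elements have real spectrum and annihilate $R_x$. They form a closed subset of a bundle with compact fibres. By Lemma 3.1 and the last paragraph, this subset has at most one point over each $x$, and its projection is dense. It is thus the graph of a continuous section. Taking the images of the boosts, we obtain an invariant continuous field $\Pi$ of timelike planes on $U$.

Fix a compact set $K\subset U$. Consider linear isometries between tangent spaces at points of $K$ which preserve $\Pi$. The factors by which such a mapping stretches the two null lines of $\Pi$ have a product bounded above and away from $0$. Its restriction to $\Pi^\perp$ is bounded as well. By Lemma 2.4, there is therefore $T>0$ such that

$$\big|\log|d\varphi_te|-\log|e|\big|\ge1 \tag{4}$$

whenever $t\ge T$, both $x$ and $\varphi_tx$ lie in $K$, and $e\in\Pi_x$ is a nonzero null vector.

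By Birkhoff's theorem, the orbit of almost every $x\in K$ spends a positive proportion of time in $K$. For such $x$, set $t_0=0$ and let $t_{j+1}$ be the first $t\ge t_j+T$ with $\varphi_tx\in K$. The time spent in $K$ before $t_j$ is at most $jT$, so that $t_j=O(j)$.

Let $e,e'$ be a null basis of $\Pi_x$, and $c_j=\log|d\varphi_{t_j}e|$. Then $\log|d\varphi_{t_j}e'|=-c_j+O(1)$. By (4), $|c_i-c_j|\ge1$ for $i\ne j$. It follows that $|c_j|\to\infty$ and $\max_{i\le j}|c_i-c_0|\ge j/2$. Thus $\limsup|c_j|/t_j>0$, and $\lambda(x)>0$. As $K$ was arbitrary, $\lambda>0$ almost everywhere in $U$.

The orthogonal projection $v^\Pi$ of $v$ onto $\Pi$ is an invariant continuous vector field. If it were nonzero somewhere, we could choose $K$ of positive measure with $v^\Pi\ne0$ on $K$. For $x$ as above, pass to a subsequence and switch $e,e'$ if necessary, so that $c_j\to+\infty$. Boundedness of $v^\Pi$ on $K$ shows that $v^\Pi_x$ is a multiple of $e'$. But then $v^\Pi$ tends to $0$ along $\varphi_{t_j}x\in K$, a contradiction.

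Therefore $v$ is orthogonal to $\Pi$, and so is spacelike or zero at each point of $U$. Finally, a nontrivial conformal field has a nonzero 2-jet at every point, and hence its zero set has measure zero. ∎

## 4. The tractor endomorphism of $v$

We recall some properties of the standard tractor bundle [5]. It is a vector bundle $\mathcal T$ of rank $n+2$, with a connection $D$ and subbundles $\mathcal L\subset\mathcal L^\perp$ of ranks $1$ and $n+1$, all naturally associated with the conformal structure.

A metric in the conformal class, defined on an open set, naturally determines there a nowhere-zero section $X$ of $\mathcal L$. Multiplying the metric by $e^{2f}$ multiplies $X$ by $e^f$. The mapping $u\mapsto D_uX$ induces an isomorphism $TM\to\mathcal L^\perp/\mathcal L$, and $\mathcal T/\mathcal L^\perp$ is dual to $\mathcal L$.

The flow of a conformal field $v$ lifts to a flow $\Phi_t$ of automorphisms of $\mathcal T$ preserving $D$, $\mathcal L$ and $\mathcal L^\perp$. Use $g$ to identify $\mathcal L$, $\mathcal L^\perp/\mathcal L$ and $\mathcal T/\mathcal L^\perp$ with $\mathbb R$, $TM$ and $\mathbb R$. By (1), $\Phi_t$ acts on them as

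$$e^{-\sigma_t},\qquad e^{-\sigma_t}d\varphi_t,\qquad e^{\sigma_t}. \tag{5}$$

Let $\pounds_v$ be the Lie derivative defined by $\Phi_t$. The difference $\mathcal A=D_v-\pounds_v$ is an endomorphism of $\mathcal T$ commuting with $\Phi_t$. In particular, its characteristic polynomial is constant along orbits. Since $[\pounds_v,D_u]=D_{[v,u]}$, the derivative $D_u\mathcal A$ equals the curvature of $D$ evaluated on $(u,v)$. Thus,

$$D\mathcal A=0\quad\text{and}\quad\Phi_t=e^{t\mathcal A}\qquad\text{at every zero of }v. \tag{6}$$

By (5), at such a zero $\mathcal A$ induces on $\mathcal L^\perp/\mathcal L$ the skew-adjoint part of $\nabla v$.

## 5. Invariant measures on $\Omega$

**Proposition 5.1.** *Let $v$ be a conformal field of a Lorentzian metric on $M$, and let $\delta>0$. There exist a compact set $K\subset\Omega$ and $\varepsilon>0$ with the following property. If $\mu$ is an absolutely continuous invariant probability measure on $\Omega$, and $\lambda\ge\delta$ holds $\mu$-almost everywhere, then $\mu(K)\ge\varepsilon$.*

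*Proof.* Otherwise there are such measures $\mu_j$ with $\mu_j(K)\to0$ for every compact $K\subset\Omega$. We may assume that they converge weakly to an invariant probability measure $\mu$ on $M$. Then $\mu$ is carried by the set where $g(v,v)=0$ and, by Remark 2.3,

$$\int\lambda\,d\mu\ge\delta. \tag{7}$$

By a *sink* we mean a zero or periodic orbit of $v$ which attracts a neighborhood of itself, and by a *source* a sink of $-v$. There are at most countably many of them. The union $W$ of their basins is open. The points of $W$ which are recurrent in both time directions lie on the sinks and sources, and so form a Lebesgue-null set. Hence $\mu_j(W)=0$, and

$$\mu(W)=0. \tag{8}$$

Next, let $s=\lim\sigma_t/t$, which exists $\mu$-almost everywhere by Birkhoff's theorem. Where $v$ is null and nonzero, the flag $\mathbb Rv\subset v^\perp\subset TM$ is invariant. The flow preserves $v$, multiplies $g$-lengths in $v^\perp/\mathbb Rv$ by $e^{\sigma_t}$, and multiplies the values of $g(v,\cdot)$ by $e^{2\sigma_t}$. By Remark 2.3, the Lyapunov exponents at $\mu$-almost every such point are

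$$0,\ s,\ \dots,\ s,\ 2s.$$

Theorem 2.2, applied to $\pm v$, shows that the ergodic components with $v\ne0$ and $s\ne0$ are carried by sinks or sources. In view of (8) and (5), this has the following consequence:

$$\text{all exponents of }d\varphi_t\text{ and of }\Phi_t\text{ vanish $\mu$-almost everywhere on }\{v\ne0\}. \tag{9}$$

Let $Z$ be the zero set of $v$. By (7)–(9), the support of $\mu|_Z$ contains a point $z$ which has $\lambda(z)>0$ and is not a source. The eigenvalues of $\nabla v_z$ then do not all have the same real part. An element of $\mathfrak{so}(1,n-1)$ has imaginary spectrum, apart from at most one real pair $\pm b$. Hence the skew-adjoint part of $\nabla v_z$ has an eigenvalue $b>0$, and so does the restriction of $\mathcal A_z$ to $\mathcal L_z^\perp$.

Choose $r\in(0,b)$ which is not the real part of an eigenvalue of $\mathcal A_z$. Let $O$ consist of the points at which $\mathcal A$ has no eigenvalue with real part $r$, and has as many eigenvalues with real part greater than $r$ as $\mathcal A_z$ does. This set is open and invariant. Over $O$, those eigenvalues define a subbundle $\mathcal T^+$ and a spectral projection $\operatorname{pr}:\mathcal T\to\mathcal T^+$. The projection is locally a contour integral of the resolvent of $\mathcal A$. It is therefore smooth, commutes with $\Phi_t$, and satisfies $D\operatorname{pr}=0$ at $z$ by (6).

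Put $Y=\operatorname{pr}X$, with $X$ determined by $g$. If $Y$ and $DY$ both vanished at $z$, then $\operatorname{pr}$ would annihilate $\mathcal L^\perp_z$, contrary to the presence of the eigenvalue $b$. Thus $Y\ne0$ almost everywhere in some open neighborhood $O'$ of $z$.

Choose a continuous function $f\ge0$ on $M$, with support in $O$ and $f(z)>0$, which depends only on the characteristic polynomial of $\mathcal A$. Both $f$ and the set $\{Y\ne0\}$ are invariant. A subsequence of the invariant measures

$$\nu_j=f\,\mathbf 1_{\{Y\ne0\}}\,\mu_j$$

converges weakly, on the compact invariant set $\operatorname{supp}f$, to an invariant measure $\nu\le f\mu$. Absolute continuity of $\mu_j$ gives $\nu_j=f\mu_j$ on $O'$. Hence $\nu=f\mu$ on $O'$, and $\nu(Z)>0$.

We now apply Remark 2.3 to the subadditive family

$$\kappa_t(x)=\log\big\|(\Phi_t|_{\mathcal T^+_x})^{-1}\big\|,\qquad \kappa=\lim_{t\to\infty}\kappa_t/t .$$

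Let $\hat X$ be the section of $\mathcal L$ determined by $\hat g$. Then $\hat Y=\operatorname{pr}\hat X$ is an invariant section of $\mathcal T^+$ over $\Omega\cap O$, nonzero $\nu_j$-almost everywhere, and

$$\kappa_t(x)\ge\log|\hat Y(x)|-\log|\hat Y(\varphi_tx)|.$$

Recurrence gives $\kappa\ge0$ almost everywhere for each $\nu_j$. By upper semicontinuity, $\int\kappa\,d\nu\ge0$.

On the other hand, (9) shows that $\kappa=0$ at $\nu$-almost every point outside $Z$, while $\kappa<-r$ on $Z\cap O$ by (6). Since $\nu(Z)>0$, we get $\int\kappa\,d\nu<0$. This contradiction completes the proof. ∎

## 6. The Lorentzian case

**Theorem 6.1.** *If a closed connected oriented Lorentzian manifold $(M,g)$ has a nonzero Pontryagin number, then the identity component of $\operatorname{Conf}(M,g)$ is compact.*

*Proof.* A connected noncompact Lie group has a one-parameter subgroup which is not relatively compact. It thus suffices to consider a conformal field $v$ with such a flow, and to show that $\int_M\mathcal P=0$ for every Pontryagin form $\mathcal P$. By Proposition 3.2 and dominated convergence, this follows once we prove that

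$$\int_{\Omega\cap\{\lambda>\delta\}}\mathcal P=0\qquad\text{for every }\delta>0. \tag{10}$$

Let $m$ denote both the volume form of $\hat g$ and the corresponding measure on $\Omega$. With $\beta$ as in Lemma 2.5, define an invariant vector field $w$ on $\Omega$ by $\iota_wm=\beta$. Then $\mathcal P=(\operatorname{div}w)\,m$. In particular, $\operatorname{div}w$ is invariant and $m$-integrable.

Fix $\delta$. Call a Borel set $E\subset\Omega$ *admissible* if it is invariant, $m(E)<\infty$, and $\lambda>\delta$ almost everywhere on $E$. For $K,\varepsilon$ as in Proposition 5.1, every admissible set satisfies

$$\varepsilon\,m(E)\le m(E\cap K)\le m(K). \tag{11}$$

Finite unions of admissible sets are admissible and hence, by (11), so are countable unions. Thus there is an admissible set $E$ of maximal measure, and it contains every other one up to a null set. In particular, it essentially contains the sets $\{\lambda>\delta,\ |\operatorname{div}w|>1/j\}$. The integral in (10) therefore equals $\int_E\operatorname{div}w\,dm$.

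The points of $E$ whose orbits miss $K$ form an admissible set, which is null by (11). We discard them. The local flow $\psi_\tau$ of $w$ is defined near $K$ for all $\tau$ in some interval $[-\tau_0,\tau_0]$. As $w$ is invariant, $\psi_\tau$ commutes with $\varphi_t$, and is defined on all of $E$ for the same $\tau$. Its Jacobian $J_\tau$ relative to $m$ is an invariant function. Consequently, $J_\tau$ and $\partial J_\tau/\partial\tau$ are bounded on $[-\tau_0,\tau_0]\times E$, since they are bounded over $K$.

The set $\psi_\tau E$ is invariant and has finite measure. For almost every $x\in E$, the limit in (2) exists both at $x$ and at $\psi_\tau x$, and $x$ is recurrent. Evaluating the relation

$$d\varphi_t(\psi_\tau x)=d\psi_\tau(\varphi_tx)\,d\varphi_t(x)\,[d\psi_\tau(x)]^{-1}$$

along return times of $x$, we see that $\lambda(\psi_\tau x)=\lambda(x)$. Thus $\psi_\tau E$ is admissible.

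The function $\tau\mapsto m(\psi_\tau E)=\int_EJ_\tau\,dm$ now has a maximum at $\tau=0$. Its derivative there, which is $\int_E\operatorname{div}w\,dm$, must vanish. This proves (10). ∎

**Corollary 6.2.** *Let $v$ be a conformal field on a closed connected oriented Lorentzian manifold $(M,g)$.*

1. *If $v$ has no zeros, then all Pontryagin numbers of $M$ vanish.*
2. *If $M$ is spin and $v$ is not identically zero, then $\hat A(M)=0$.*
3. *If some Pontryagin number of $M$ is nonzero, then $v$ is Killing both for a Riemannian metric and for a metric conformal to $g$.*

*Proof.* For (3), average a Riemannian metric, and also $g$, over the compact group of Theorem 6.1. The other two assertions then follow from Theorem 2.1. ∎

## 7. Killing fields arising from two circle actions

Let $F$ be a closed connected oriented manifold with two actions of $S^1=\mathbb R/\mathbb Z$, generated by vector fields $\xi$ and $\eta$. They need not commute. We assume that

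$$\eta\ \text{ has no zeros.} \tag{12}$$

The construction below uses the two actions over different parts of a base manifold. That local torus actions without fixed points can coexist with nonzero characteristic numbers is known from an example of Januszkiewicz, described in [10]. What we need in addition is a single vector field preserving a metric.

**Proposition 7.1.** *There exist a closed connected oriented surface $B$ and a principal circle bundle $Q\to B\times T^2$, whose Euler class $c$ satisfies $c^2[B\times T^2]=\pm2$, with the following property. For any $F,\xi,\eta$ as in (12), the bundle $M=Q\times_{S^1}F$ associated with the action of $\xi$ has a metric of type $(2,\dim M-2)$ admitting a Killing field without zeros.*

*Proof.* A torus with an open disc removed is a disc with two bands attached, and so it can be immersed in $\mathbb R^2$. Multiply it by $[0,1]$, round the corners, and take the boundary. This yields a closed oriented surface $B$ and an immersion $a=(a_1,a_2,a_3):B\to\mathbb R^3$ such that $a_3=0$ on an open set $B_0$ diffeomorphic to a punctured torus. After a translation, $a_1>0$ everywhere. On $B_0$, the functions $a_1,a_2$ are local coordinates, with partial derivatives $\partial_1,\partial_2$.

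Choose a mapping $\rho=(\rho_1,\rho_2):B\to\mathbb R^2/\mathbb Z^2$ of degree $\pm1$ which is zero outside a compact set $C\subset B_0$. With $i,j\in\{1,2\}$, define $\zeta:B\to\mathbb R^2/\mathbb Z^2$ and $h:B\to\mathbb R$ by

$$\zeta_i=\rho_i+\sum_ja_j\,\partial_i\rho_j,\qquad h=\sum_{i,j}a_ia_j\,\partial_i\rho_j,$$

both being zero outside $C$. Then $\zeta$ is homotopic to $\rho$. For a local lift of $\rho$ and $G=a_1\rho_1+a_2\rho_2$, we have $\zeta_i=\partial_iG$ and $h=a_1\zeta_1+a_2\zeta_2-G$. Hence

$$dh=a_1\,d\zeta_1+a_2\,d\zeta_2. \tag{13}$$

Let $y=(y_1,y_2)$ be the coordinates of $T^2=\mathbb R^2/\mathbb Z^2$. The quotient of $\mathbb R^2\times T^2\times S^1$ by the transformations $(x,y,z)\mapsto(x+l,\,y,\,z-l\cdot y)$, $l\in\mathbb Z^2$, is a circle bundle over $T^2\times T^2$ with the connection form $dz+x\cdot dy$. Let $Q$ be its pullback under $\zeta\times\mathrm{Id}$. The connection form $\vartheta$ of $Q$ has

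$$d\vartheta=d\zeta_1\wedge dy_1+d\zeta_2\wedge dy_2,$$

so that $c^2[B\times T^2]=\pm2$. Over $(B\smallsetminus C)\times T^2$, the bundle and its connection are trivial. The corresponding part of $M$ is thus $(B\smallsetminus C)\times T^2\times F$.

Put $u=a_1\,\partial/\partial y_1+a_2\,\partial/\partial y_2$, and let $\tilde u$ be its lift to $Q$ with $\vartheta(\tilde u)=h$. By (13),

$$\pounds_{\tilde u}\vartheta=\iota_ud\vartheta+dh=0. \tag{14}$$

Over $B_0$, let $v$ be the vector field on $M$ induced by $\tilde u$. Over $B\smallsetminus C$, set $v=u+a_3\eta$. The definitions agree on the overlap, where $h=a_3=0$. As $a_1>0$, the field $v$ has no zeros.

By (12), $F$ has an $\eta$-invariant Riemannian metric $\gamma$ with $\gamma(\eta,\eta)=1$. Choose Riemannian metrics $\gamma_b$ on $F$, depending smoothly on $b\in B_0$, which equal a fixed $\xi$-invariant metric near $C$, and equal $\gamma$ outside a larger compact set $C'\subset B_0$. Over $B_0$ we set

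$$g=da_1\odot dy_2-da_2\odot dy_1+\gamma_b, \tag{15}$$

where $\gamma_b$ is evaluated on vertical components relative to the connection. This metric has type $(2,\dim M-2)$.

Since $\pounds_vdy_i=da_i$ and $\pounds_vda_i=0$, the difference of the first two terms is invariant. So is the last term: near $C$ this follows from (14) and $\xi$-invariance, while over $B_0\smallsetminus C$ the flow moves only the $T^2$ factor.

Over $B\smallsetminus C'$, introduce

$$\theta=(\theta_1,\theta_2,\theta_3)=(dy_1,\,dy_2,\,\gamma(\eta,\cdot)),\qquad \gamma'=\gamma-\theta_3^2 .$$

The tensor $\gamma'$ is $\eta$-invariant and has $\eta$ in its nullspace. It follows that $\pounds_v\gamma'=0$, while $\pounds_v\theta=da$. Let $N=(N_1,N_2,N_3)$ be the unit normal of the immersion $a$ which equals $(0,0,1)$ on $B_0$. With the alternating symbol $\epsilon_{ijl}$, put

$$g=\sum_{i,j,l=1}^3\epsilon_{ijl}\,N_i\,da_j\odot\theta_l+(N\cdot\theta)^2+\gamma'. \tag{16}$$

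Over $B_0\smallsetminus C'$ this agrees with (15). At any other point, a simultaneous rotation of $N,da,\theta$ taking $N$ to $(0,0,1)$ reduces (16) to the same algebraic form, with $da_1,da_2$ independent. Hence (16) is nondegenerate, of the same type. Finally,

$$\pounds_vg=\sum_{i,j,l}\epsilon_{ijl}\,N_i\,da_j\odot da_l+2\,(N\cdot\theta)\odot(N\cdot da)=0,$$

by skew-symmetry and since $N\cdot da=0$. ∎

**Remark 7.2.** The manifold $M$ fibres over a circle, and so its signature is zero. As $B\times T^2$ is stably parallelizable, the Pontryagin classes of $M$ are those of its vertical tangent bundle $\mathcal V$.

## 8. Two kinds of fibres

We denote by $s_k$ the Pontryagin number of a $4k$-manifold corresponding to the sum of the $2k$-th powers of the formal Chern roots. Thus, $s_2=p_1^2-2p_2$.

**Lemma 8.1.** *For each $k\ge3$, one can choose $F,\xi,\eta$ in Proposition 7.1 so that $\dim M=4k$ and*

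$$s_k[M]=\pm(2k-2)(2k-4)(2k+1).$$

*Proof.* Let $L$ be a complex line bundle of degree one over another copy of $T^2$, with first Chern class $l$. Set

$$F=\mathbb P(L\oplus L^{-1}\oplus\mathbb C^{2k-4}),$$

and let $\xi$ act by scalar multiplication on $L$ alone. The bundle $L\oplus L^{-1}$ is smoothly trivial. Hence $F$ is diffeomorphic to $T^2\times\mathbb{CP}^{2k-3}$, which provides a free circle action $\eta$.

Now $M$ is the projectivization of a bundle of rank $2k-2$ over $B\times T^2\times T^2$, with Chern roots $x_i$ equal to $l+c,\,-l,\,0,\dots,0$. Here $l^2=c^3=0$, while $lc^2$ evaluates to $\pm2$. If $x$ is the hyperplane class, then $\mathcal V\oplus\mathbb C$ has the Chern roots $x+x_i$.

Put $d=2k$. The fibre integrals of $x^{d-3},x^{d-2},x^{d-1},x^d$ are the homogeneous components of $(1+c-lc)^{-1}$, namely

$$1,\qquad -c,\qquad c^2+lc,\qquad -2lc^2 .$$

The sums $\sum_ix_i^j$ for $j=0,1,2,3$ are $d-2$, $c$, $c^2+2lc$ and $3lc^2$. The fibre integral of $\sum_i(x+x_i)^d$ is therefore $lc^2$ times

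$$-2(d-2)+d-2\binom d2+3\binom d3=\frac{(d-2)(d-4)(d+1)}2 .$$

This gives the required value. ∎

**Lemma 8.2.** *One can choose $F,\xi,\eta$ in Proposition 7.1 so that $\dim M=8$ and $s_2[M]=\pm20$.*

*Proof.* We take

$$F=2\,\mathbb{CP}^2\ \#\ 2\,\overline{\mathbb{CP}}{}^2\ \#\ 3\,(S^1\times S^3).$$

To construct $\eta$, let $X_r$, for $r=1,2$, be $S^1\times S^3$ with the circle acting only on $S^3\subset\mathbb C^2$, with weights $(1,r)$. Remove a thin invariant tubular neighborhood $S^1\times D^3$ of a free orbit from each $X_r$. Glue the boundaries equivariantly, by the identity of $S^1$ times a reflection of $S^2$. The resulting manifold $X$ has a circle action without fixed points.

Both orbits are null-homotopic and hence, in dimension four, isotopic to round circles in coordinate balls. The complements of their neighborhoods are thus $X_r\#(D^2\times S^2)$. It follows that $X=X_1\#X_2\#S$ for some $S^2$-bundle $S$ over $S^2$.

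The manifold $X$ is not spin. Indeed, the loops traced by oriented frames under the action are all freely homotopic, so that either all or none of them would lift to loops in a spin structure. However, $X$ contains invariant open sets equivariantly diffeomorphic to spherical shells in $\mathbb C^2$, with weights $(1,1)$ and $(1,2)$. A shell has a unique spin structure, to which the loops lift in the first case but not in the second.

Hence $S=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. Gluing in another copy of $X_1$ in the same way adds the summands $S^1\times S^3$ and $S'$, with $S'$ again an $S^2$-bundle over $S^2$. For either choice of $S'$, there is a standard diffeomorphism $S\#S'\cong S\#S$. This yields an action on $F$ satisfying (12).

To construct $\xi$, start with the linear action on $\mathbb{CP}^2$ having the weights $(0,1,2)$. Its fixed points have the tangent weights $(1,2)$, $(-1,1)$ and $(-2,-1)$. A second copy of $\mathbb{CP}^2$, with the weights $(0,1,1)$, has a fixed line and a fixed point with tangent weights $(1,1)$. Form the equivariant oriented connected sum at the points of types $(-1,1)$ and $(1,1)$. Then blow up two points of the fixed line, creating two isolated fixed points of type $(-1,1)$. Finally, form equivariant connected sums, at points of the fixed surface, with three copies of $S^1\times S^3$ on which the circle rotates $S^3$ about a great circle. We obtain an action on $F$ whose fixed-point set consists of a surface and four points. The products of the tangent weights at these points are $2,2,-1,-1$.

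As $\mathcal V$ has rank four, $p_2(M)=e(\mathcal V)^2$. We integrate it over the fibre by the localization formula [1]. A fixed component $\Sigma$ contributes the integral of $e(T\Sigma)^2$ times the equivariant Euler class of its normal bundle. For a surface this is zero, and for a point it is $c^2$ times the product of the weights. Thus

$$p_2[M]=(2+2-1-1)\,c^2[B\times T^2]=\pm4 .$$

By Remark 7.2 and the signature theorem, $p_1^2[M]=7p_2[M]$. Hence $s_2[M]=5p_2[M]=\pm20$. ∎

## 9. Metrics of index greater than one

**Theorem 9.1.** *Let $k\ge2$.*

1. *Some closed connected oriented $4k$-manifold $M_k$ with $s_k[M_k]\ne0$ has a metric of index two admitting a Killing field without zeros.*
2. *Every closed oriented $4k$-manifold with zero signature has a positive multiple which is cobordant to a manifold, possibly disconnected, with such a metric and Killing field. Hence a linear combination of Pontryagin numbers vanishing on all manifolds of the latter kind is a multiple of the signature.*
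3. *If $k\ge3$, $p+q=4k$ and $p,q\ge2$, then some closed connected oriented manifold with a nonzero Pontryagin number has a metric of type $(p,q)$ admitting a Killing field without zeros.*

*Proof.* Assertion (1) follows from Proposition 7.1 and Lemmas 8.1 and 8.2.

By Thom's theorem [20, §§16–18], the rational oriented cobordism ring is the polynomial ring on any sequence of manifolds, one in each dimension $4j>0$, with $s_j\ne0$. It thus equals $\mathbb Q[\mathbb{CP}^2,M_2,M_3,\dots]$. The signature is a ring homomorphism, equal to $1$ on $\mathbb{CP}^2$ and, by Remark 7.2, to $0$ on each $M_j$. Its kernel is therefore the ideal generated by the $M_j$. The class of manifolds with a metric of index two and a nowhere-zero Killing field is closed under disjoint unions, reversal of orientation, and products with Riemannian manifolds. This proves (2).

For (3), let $N=5\,\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2\#4(S^1\times S^3)$. Its Euler characteristic is $0$, and $p_1[N]=12$. Let $L$ be the complex line bundle over $N$ with first Chern class $(3,1,1,1,1;1)$ in the standard basis. This class reduces to $w_2(N)$ and has square $12$. Oriented rank-four bundles over a closed connected oriented four-manifold are determined by $w_2$, $p_1$ and the Euler class [14]. Hence $TN\cong L\oplus\mathbb R^2$, and $N$ carries metrics of all types.

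The product $M_2\times N^{k-2}$ is nonzero in the rational cobordism ring. It has product metrics of type $(p,4k-p)$, with a nowhere-zero Killing field, whenever $2\le p\le4k-6$. As $4k-6\ge2k$, the remaining types arise by changing the sign of the metric. ∎

We conclude with an example showing that Theorem 6.1 does not extend from the identity component to the whole group.

Let $T^4$ be the product of a Euclidean two-torus and a flat Lorentzian two-torus whose metric is invariant under a hyperbolic matrix $A\in\mathrm{SL}(2,\mathbb Z)$. Let $L$ be the tensor product of Hermitian line bundles of degree one over the two factors, with connections of constant curvature. After composition with a suitable translation, $\mathrm{Id}\times A$ lifts to an automorphism of $L$ preserving the connection.

The base metric, the connection and the Fubini–Study metric of the fibres define a Lorentzian metric on the eight-manifold $\mathbb P(L\oplus\mathbb C^2)$. The lift induces an isometry whose powers have unbounded differentials, so that the conformal group is noncompact. Nevertheless, the localization argument of Lemma 8.2 gives $p_2=c_1(L)^2[T^4]=2$.

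## References

1. M. F. Atiyah, R. Bott, The moment map and equivariant cohomology, *Topology* 23 (1984), 1–28.
2. M. F. Atiyah, F. Hirzebruch, Spin-manifolds and group actions, in: *Essays on Topology and Related Topics*, Springer, 1970, 18–28.
3. G. Atkinson, Recurrence of co-cycles and random walks, *J. London Math. Soc.* (2) 13 (1976), 486–488.
4. A. Avez, Characteristic classes and Weyl tensor: applications to general relativity, *Proc. Nat. Acad. Sci. USA* 66 (1970), 265–268.
5. T. N. Bailey, M. G. Eastwood, A. R. Gover, Thomas's structure bundle for conformal, projective and related structures, *Rocky Mountain J. Math.* 24 (1994), 1191–1217.
6. P. Baum, J. Cheeger, Infinitesimal isometries and Pontryagin numbers, *Topology* 8 (1969), 173–193.
7. R. Bott, Vector fields and characteristic numbers, *Michigan Math. J.* 14 (1967), 231–244.
8. M. Campanino, Two remarks on the computer study of differentiable dynamical systems, *Comm. Math. Phys.* 74 (1980), 15–20.
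9. Y. Carrière, Les propriétés topologiques des flots riemanniens retrouvées à l'aide du théorème des variétés presque plates, *Math. Z.* 186 (1984), 393–400.
10. J. Cheeger, M. Gromov, Collapsing Riemannian manifolds while keeping their curvature bounded. I, *J. Differential Geom.* 23 (1986), 309–346.
11. S.-S. Chern, J. Simons, Characteristic forms and geometric invariants, *Ann. of Math.* 99 (1974), 48–69.
12. G. D'Ambra, M. Gromov, Lectures on transformation groups: geometry and dynamics, *Surveys in Differential Geometry* 1 (1991), 19–111.
13. T. de Kok, A Pontryagin class obstruction for purely electric and purely magnetic Weyl curvature tensors, arXiv:2604.03707.
14. A. Dold, H. Whitney, Classification of oriented sphere bundles over a 4-complex, *Ann. of Math.* 69 (1959), 667–677.
15. S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, A local Lorentzian Ferrand–Obata theorem for conformal vector fields, arXiv:2511.03713.
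16. C. Frances, K. Melnick, The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds, *J. Reine Angew. Math.* 803 (2023), 183–218.
17. M. Gromov, Rigid transformations groups, in: *Géométrie différentielle (Paris, 1986)*, Hermann, 1988, 65–139.
18. S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.
19. K. Melnick, V. Pecastaing, The conformal group of a compact simply connected Lorentzian manifold, *J. Amer. Math. Soc.* 35 (2022), 81–122.
20. J. W. Milnor, J. D. Stasheff, *Characteristic Classes*, Princeton University Press, 1974.
21. V. Pecastaing, Lorentzian manifolds with a conformal action of SL(2,R), *Comment. Math. Helv.* 93 (2018), 401–439.
22. I. Prokhorenkov, K. Richardson, Singular Riemannian flows and characteristic numbers, arXiv:1708.04334.
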